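\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\numberwithin{equation}{section}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Prym}{Prym}

\title{The exact number of moduli of generalized Prym varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Galois cover of curves and an irreducible rational representation of its group define an abelian variety, called a generalized Prym variety. We determine, for every $g$, the largest number of moduli of a family of such varieties of dimension $g$, all finite groups being allowed. It is $g(g+1)/2$ for $g\leq 6$, $2g+13$ for $7\leq g\leq 13$, and $3g$ for $g\geq 13$. In particular, a very general principally polarized abelian variety is isogenous to a generalized Prym variety if and only if its dimension is at most six. In dimension seven, the covers with group $W(E_8)$ yield a hypersurface.
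\end{abstract}

\maketitle

General abelian varieties of small dimension can be described by covers of curves. By a theorem of Wirtinger \cite{Wir95,Bea77}, a general principally polarized complex abelian variety of dimension $g\leq 5$ is the Prym variety of an \'etale double cover. The construction extends to any Galois cover $X\to C$ of smooth projective curves. If $G$ is its group and $\Lambda$ is a $\Z[G]$-lattice, the \emph{generalized Prym variety} is
$$\Prym_\Lambda(X)=\Hom_G(\Lambda,JX)^0 .$$
For $\Lambda\otimes\Q$ irreducible, these are the factors of the group algebra decomposition of the Jacobian $JX$ \cite{Don93,Kan95,LR04}. Answering a conjecture of Kanev, Alexeev, Donagi, Farkas, Izadi and Ortega \cite{ADFIO} proved that the general principally polarized abelian sixfold arises in this way up to isogeny, with $G=W(E_6)$ and $\Lambda=E_6$.

\medskip

This leaves open whether other groups can do the same in dimension $7$, $8$, and so on, and if not, how close they can come. Counting branch points does not decide the question: for a fixed $g$ their number is unbounded, as one sees with the symmetric groups. We answer it in every dimension. The main step concerns the parabolic cohomology $H^1(C,j_*V)$ of a local system $V$ with finite monodromy. We denote by $b(V)$ its dimension, and by $m(V)$ the number of moduli of its Hodge structure when the curve and the singular points vary (see \S\ref{invariants}).

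\begin{theo}\label{theo1}
Let $V$ be an irreducible complex local system with finite monodromy on a punctured smooth projective curve. Then
$$m(V)\leq \max\left\{\tfrac32\, b(V),\ b(V)+13,\ 24\right\}.$$
\end{theo}

Fix $G$, a lattice $\Lambda$ with $\Lambda\otimes\Q$ irreducible, and a topological type of $G$-cover. The varieties $\Prym_\Lambda(X)$ then form a family over a Hurwitz space. Its number of moduli is the dimension of its image in a moduli space of polarized abelian varieties. Let $\mu(g)$ be the maximum of this number over all such families of relative dimension $g$. We combine Theorem~\ref{theo1} with a study of degenerating $W(E_8)$-covers to compute it.

\begin{theo}\label{theo2}
We have
$$\mu(g)=\begin{cases}
g(g+1)/2 & \text{if } 1\leq g\leq 6,\\
2g+13 & \text{if } 7\leq g\leq 13,\\
3g & \text{if } g\geq 13.
\end{cases}$$
For every $g\geq 7$, there is a family with $G=W(E_8)$ and $\Lambda=E_8$ which has exactly $2g+13$ moduli. For $g=7$ its image is a hypersurface.
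\end{theo}

\begin{theo}\label{theo3}
A very general principally polarized abelian variety of dimension $g$ is isogenous to a generalized Prym variety if and only if $g\leq 6$.
\end{theo}

The proof of Theorem~\ref{theo1} uses the classification of finite simple groups. Its strategy comes from the work on monodromy groups of covers of small genus and of the generic curve \cite{GT90,GM98,GSh07}, which deals with permutation representations. Large eigenspaces in primitive linear groups are studied in \cite{GS03,GTi12}. Reaching the threshold $g=7$ requires explicit estimates that we establish in \S\ref{section2}. For the lower bound in Theorem~\ref{theo2} we use the method of maximal degeneration of \cite{ADFIO}, with a configuration of roots for which the computation can be done by hand.

\section{Parabolic cohomology and primitive linear groups}

\subsection{Invariants of a local system}\label{invariants}

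Let $C$ be a smooth projective curve of genus $h$ with $n$ marked points, and let $j$ be the inclusion of their complement. Let $V$ be an irreducible local system of rank $k$ on this complement, with finite monodromy group $G$ and local monodromies $T_1,\dots,T_n$. We identify $V$ with a representation of $G$, and we denote by $X\to C$ the associated $G$-cover.

\medskip\noindent
\textbf{Parabolic cohomology.} We set
$$H(V)=H^1(C,j_*V)=(H^1(X,\C)\otimes V)^G,\qquad b(V)=\dim H(V).$$
This space contains the Hodge subspace $(H^{1,0}(X)\otimes V)^G$. Neither of them changes if $X$ is replaced by a larger Galois cover. For $T\in G$, let $c_V(T)$ be the rank of $T-1$ on $V$. If $V$ is not trivial, the Euler--Poincar\'e formula reads
\begin{equation}\label{euler}
b(V)=k(2h-2)+\sum_{i=1}^n c_V(T_i).
\end{equation}
It holds more generally for any local system with finite monodromy and no nonzero invariant vector.

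\medskip\noindent
\textbf{Number of moduli.} When the pointed curve varies in its Teichm\"uller space, the Hodge subspaces of the $H(V^\sigma)$, where $V^\sigma$ runs through the Galois conjugates of $V$, define a holomorphic map to a product of Grassmannians. We denote by $m(V)$ its generic rank. Forgetting a point with $T_i=1$ changes neither $b(V)$ nor $m(V)$, and we have
\begin{equation}\label{trivial}
m(V)\leq\max\{1,\,3h-3+n\}.
\end{equation}

\begin{lemm}\label{lower}
Let $U$ be an irreducible representation of a subgroup $G_1\subset G$, seen as a local system on the punctured curve $X/G_1$. If $\Ind_{G_1}^GU=V\oplus V_0$ with $H(V_0)=0$, then $b(V)=b(U)$ and $m(V)\leq m(U)$.
\end{lemm}

\begin{proof}
Frobenius reciprocity gives isomorphisms $H(V^\sigma)\simeq H(U^\sigma)$, which are flat and respect the Hodge subspaces. The period map of $V$ is thus the composition of that of $U$ with the holomorphic map of Teichm\"uller spaces $C\mapsto X/G_1$.
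\end{proof}

\subsection{Primitive linear groups}\label{primitive}

Assume that $G\subset\mathrm{GL}(V)$ is \emph{primitive}, that is, $V$ is irreducible and is not induced from a proper subgroup. By Clifford's theorem, the restriction of $V$ to a normal subgroup is isotypic. In particular, abelian normal subgroups are scalar. Let $F$ be the Fitting subgroup of $G$. Recall that the \emph{components} of $G$ are its quasisimple subnormal subgroups, and that they commute with one another. The restriction of $V$ to their product is a multiple of $\bigotimes_L V_L$, where $V_L$ is a faithful irreducible representation of the component $L$. Since the generalized Fitting subgroup contains its centralizer, an element of $G$ which centralizes $F$ and all the components is scalar.

\medskip\noindent
\textbf{Eigenspaces.} For $x\in G$, we set $\delta(x)=\min_{\zeta\in\C}\rk(x-\zeta)/k$. We have $\delta(x^i)\leq\delta(x)\leq c_V(x)/k$. Let $y\in G$ and $[x,y]=xyx^{-1}y^{-1}$. The rank of $x-yxy^{-1}$ is at most $2k\delta(x)$, hence
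\begin{equation}\label{comm}
\delta(x)\geq\frac{\rk([x,y]-1)}{2k}\geq\frac14\Big(1-\frac{\mathrm{Re}\,\tr[x,y]}{k}\Big).
\end{equation}

\medskip\noindent
\textbf{Generation by conjugates.} Suppose that $x$ normalizes a component $L$, and that $\alpha$ conjugates of $x$ under $L$ generate a group which induces all the inner automorphisms of $S=L/Z(L)$. The derived group of this group lies in $L$ and maps onto $S$, so it is $L$. Since $V^L=0$, the $\alpha$ conjugates have no common eigenvector. Therefore
\begin{equation}\label{alpha}
\delta(x)\geq 1/\alpha .
\end{equation}
We will use the following known bound.

\begin{prop}[\cite{GS03,DPZ14}]\label{GS}
Let $S$ be a nonabelian finite simple group which is sporadic, exceptional of Lie type, alternating of degree at most $12$, or classical with natural module of dimension at most $11$. If $x\in\mathrm{Aut}(S)$ has prime order, then some $11$ conjugates of $x$ under $S$ generate a group containing $S$.
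\end{prop}

For the groups which are not sporadic, see \cite[Th.\,4.1, 4.2, 5.1 and Lemma 6.1]{GS03}. In a sporadic group, six conjugates of an involution suffice, and so do four conjugates of a nontrivial element of odd order \cite[Th.\,3.1]{DPZ14}. An outer involution inverts such an element by the Baer--Suzuki theorem, so eight of its conjugates suffice.

\section{Proof of Theorem \ref{theo1}}\label{section2}

\noindent
\textbf{Plan of the proof.} There are four steps.
\begin{enumerate}
\item In a primitive group, an element with a very large eigenspace requires an alternating component whose Young diagram has a long first row (Lemmas \ref{fitting} to \ref{alternating}).
\item For such a component, we compare the character of $V$ with a permutation character (Lemma \ref{character}).
\item If $C=\PP^1$ and $b(V)$ is small compared with $n$, the Riemann--Hurwitz formula then forces $V$ to be the tensor product of a standard representation and a local system without parabolic cohomology (Proposition \ref{main}).
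\item In this case, as in the imprimitive case, Lemma \ref{lower} lowers the rank, and we conclude by induction.
\end{enumerate}

\medskip
In the next three lemmas, $G\subset \mathrm{GL}(V)$ is primitive and $x\in G$.

\begin{lemm}\label{fitting}
If $x$ does not centralize $F$, or does not normalize every component, then $\delta(x)\geq 1/4$.
\end{lemm}

\begin{proof}
The group $F$ has class at most $2$: otherwise the penultimate nontrivial term of its lower central series would be abelian, normal in $G$ and not scalar. Its centre is scalar. A nonscalar $z\in F$ is therefore conjugate to $\zeta z$ for a scalar $\zeta\neq1$, and has trace $0$. Thus $\rk(z-1)\geq k/2$ for all $z\in F\setminus\{1\}$, and \eqref{comm} gives the first assertion.

If $xLx^{-1}\neq L$, we use Burnside's theorem to choose $y\in L$ of trace $0$ on $V_L$. As $xyx^{-1}$ and $y^{-1}$ act on different tensor factors, $\tr[x,y]=0$, and we apply \eqref{comm} again.
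\end{proof}

The following estimate is obtained by restriction to a unipotent radical, a technique used by Gluck \cite{Glu93}. In characteristic $2$, we regard the orthogonal groups of odd dimension as symplectic groups.

\begin{lemm}\label{classical}
Let $L$ be a component such that $S=L/Z(L)$ is classical, with natural module $W$ of dimension at least $12$. If $x$ normalizes $L$ without centralizing it, then $\delta(x)\geq1/12$ and $k\geq 25$.
\end{lemm}

\begin{proof}
The space $W$ is defined over $\F=\F_q$, or over $\F=\F_{q^2}$ in the unitary case. The universal central extension $\widetilde S$ of $S$ is $\mathrm{SL}(W)$, $\mathrm{SU}(W)$, $\mathrm{Sp}(W)$ or $\mathrm{Spin}(W)$. It acts on $V$ through $L$, and $x$ induces a nontrivial automorphism of $\widetilde S$, which preserves the set of long root elements.

\smallskip
We first find a long root element $y$ such that $z=x(y)y^{-1}$ satisfies $2\leq\dim(z-1)W\leq4$. In the orthogonal case, any $y$ with $x(y)\neq y$ works, since $y-1$ has rank $2$ on $W$ and $\Omega(W)$ contains no element $z$ with $\rk(z-1)=1$. In the other cases $y$ is a transvection, and it is enough that $y$ and $x(y)$ have different centres and different axes. In the unitary and symplectic cases, we take for centre an isotropic point moved by $x$. In the linear case, $x$ is a collineation or a correlation of $\PP(W)$. A nontrivial collineation moves some point, hence also some hyperplane through this point. For a correlation, once the centre is chosen, at most two axes are excluded.

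\smallskip
We next choose a vector $v$ fixed by $z$ and not in $(z-1)W$. When there is a form, we also require $v$ to be singular. This is possible because $\ker(z-1)=((z-1)W)^\perp$ contains a nondegenerate subspace of dimension at least $4$. We set $\overline W=W/\F v$ in the linear case and $\overline W=v^\perp/\F v$ otherwise. Then $\dim\overline W\geq10$, and $z-1$ has the same rank on $\overline W$ as on $W$. Thus
$$[\overline W:\overline W^z]\geq|\F|^2\geq4 .$$
Let $P\subset \widetilde S$ be the stabilizer of $v$, which contains $z$. Let $Q\subset P$ be the unipotent radical of the stabilizer of $\F v$, and $Q^-$ an opposite radical. The spaces $V^Q$ and $V^{Q^-}$ have the same dimension. Indeed, $Q$ and $Q^-$ are conjugate if there is a form. In the linear case they have the same order, and all their nontrivial elements are conjugate transvections. As $Q$ and $Q^-$ generate $\widetilde S$, we get $\dim V^Q\leq k/2$.

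For a $P$-orbit $O$ of nontrivial irreducible characters of $Q$, let $V_O$ be the sum of the corresponding isotypic subspaces. We claim that
\begin{equation}\label{third}
|\tr(z\,|\,V_O)|\leq\tfrac13\dim V_O .
\end{equation}
In the unitary and symplectic cases, let $Z\subset Q$ be the group of transvections with centre $\F v$. Otherwise, let $Z=1$. The group $P$ centralizes $Z$, and the character group of $Q/Z$ is isomorphic to $\overline W$, compatibly with $P$.

\smallskip\noindent
(Case 1) The characters in $O$ are not linear. Then $S$ is unitary, or symplectic with $q$ odd, so $|\F|\geq3$. The group $Q$ is a Heisenberg group with centre $Z$, and $O$ consists of one representation $\theta$, of degree $|\overline W|^{1/2}$. On $V_O=\theta\otimes\C^a$, the element $z$ acts as $z_1\otimes z_2$ with $z_1,z_2$ unitary. Conjugation by $z_1$ permutes, up to scalars of modulus one, a basis of $\End(\theta)$ indexed by $\overline W$. Hence $|\tr z_1|^2\leq|\overline W^z|\leq|\overline W|/9$, which gives \eqref{third}.

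\smallskip\noindent
(Case 2) The characters in $O$ are linear. It is enough to show that $z$ fixes at most one third of $O$. We describe $O$ as a fibre of a map $\Phi:A\to K$, with at most one point removed. If the characters are trivial on $Z$, we take $A=\overline W$ and use Witt's theorem. The map $\Phi$ is then the quadratic or hermitian norm with values in $K=\F_q$, while $K=0$ in the linear and symplectic cases. If they are not trivial on $Z$, then $S$ is symplectic and $q$ is even. The characters with a given restriction to $Z$ then correspond to the quadratic forms on $\overline W$ which polarize to the symplectic form. These make up an affine space $A$ over $\overline W$, and $\Phi$ is the Arf invariant with values in $K=\F_2$.

In all cases, if $\psi$ is a nontrivial character of $K$, the function $\psi\circ\Phi$ is quadratic with nondegenerate polar form. Its sum over an affine subspace of direction $B$ therefore has modulus at most $(|B|\,|B^\perp|)^{1/2}=|A|^{1/2}$. The fixed set $A^z$ is empty or is an affine subspace with at most $|A|/4$ points. By Fourier inversion on $K$,
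$$|O|\geq\frac{|A|}{|K|}-|A|^{1/2},\qquad |O^z|\leq\frac{|A|}{4|K|}+|A|^{1/2}.$$
Since $|A|^{1/2}\geq q^5\geq16|K|$, we obtain $|O^z|/|O|\leq(\frac14+\frac1{16})/(1-\frac1{16})=\frac13$.

\smallskip
This proves \eqref{third}. Consequently $|\tr z|\leq k/2+k/6$, and \eqref{comm} gives $\delta(x)\geq1/12$. Finally, some $V_O$ is nonzero, and in both cases its dimension is at least $|\overline W|^{1/2}\geq32$.
\end{proof}

We denote by $S^\lambda$ the irreducible representation of $\mathfrak S_N$ attached to a partition $\lambda$, and by $\chi_\lambda$ its character. We say that a component $L$ is \emph{small} if $L=\mathfrak A_N$ with $N\geq13$, if $V_L$ is a constituent of some $S^\lambda$ with $\ell:=N-\lambda_1\leq N/2$, and if
$$\tau(L):=\frac{\ell(N-1-\ell)}{(N-1)(N-2)}<\frac1{11}.$$
In this situation we set $t=\ell/(N-1)$. Then $t(1-t)<\tau(L)$, so $t<1/9$. In particular $\lambda$ is not self-conjugate, and $V_L$ is the restriction of $S^\lambda$.

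\begin{lemm}\label{alternating}
Let $L$ be a component with $L/Z(L)=\mathfrak A_N$ and $N\geq13$, which $x$ normalizes without centralizing it. Then $\delta(x)\geq\tau(L)$ if $L$ is small, and $\delta(x)\geq1/11$ otherwise.
\end{lemm}

\begin{proof}
Let $\sigma\in\mathfrak S_N\setminus\{1\}$ be the permutation induced by $x$.

Suppose first that $\sigma$ is an involution without fixed point. We write $N=2a$ and view $\sigma$ as the exchange of two copies of $\{1,\dots,a\}$. Let $y_1,y_2$ generate $\mathfrak A_a$. The four elements $\sigma\cdot(y,y^{-1})$ with $y\in\{1,y_1,y_2,y_1y_2\}$ are $\mathfrak A_N$-conjugates of $\sigma$. The group that they generate contains a nontrivial element of $1\times\mathfrak A_a$, hence contains $\mathfrak A_a\times\mathfrak A_a$. We add a fifth conjugate which does not preserve the partition into two copies. We get a primitive permutation group containing a $3$-cycle, hence containing $\mathfrak A_N$. Thus $\delta(x)\geq1/5$ by \eqref{alpha}.

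In all other cases there is $y\in\mathfrak A_N$ such that $[\sigma,y]$ is a $3$-cycle. If a point $a$ lies in a cycle of length at least $4$, we take $y=(a,\sigma a,\sigma^2a)$. If there is no such cycle, $\sigma$ has a cycle of length $3$, or has cycles of lengths $2$ and $1$. In both situations a transposition $y$ works, and we make it even by multiplying it on the right by an odd permutation commuting with $\sigma$. So some commutator $z=[x,y]\in L$ lifts a $3$-cycle.

If $L$ is the double cover of $\mathfrak A_N$, then $z$ is a noncentral element of a subgroup $\mathrm{SL}_2(\F_3)$ whose central involution acts by $-1$. The irreducible constituents of $V$ under this subgroup have dimension $2$, and $z$ is scalar on none of them. Hence $\rk(z-1)\geq k/2$ and $\delta(x)\geq1/4$.

If $L=\mathfrak A_N$, then $V_L$ is a constituent of some $S^\lambda$ whose first row is at least as long as its first column. The sum of the $N(N-1)(N-2)/3$ three-cycles acts on $S^\lambda$ by the scalar $\Sigma_\lambda-\binom N2$, where $\Sigma_\lambda$ is the sum of the squares of the contents of the boxes of $\lambda$. Since $\rk(z-1)=\frac23(k-\tr z)$, the first inequality of \eqref{comm} gives
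$$\delta(x)\geq\frac13\Big(1-\frac{\chi_\lambda(z)}{\chi_\lambda(1)}\Big)=\frac{\sum_{i=0}^{N-1}i^2-\Sigma_\lambda}{N(N-1)(N-2)} .$$
If we list row by row the $\ell$ boxes outside the first row, the $i$-th one has content at most $i$ in absolute value. The numerator is thus at least
$$\sum_{i=1}^\ell\big((N-\ell-1+i)^2-i^2\big)=N\ell(N-1-\ell).$$
This settles the case $\ell\leq N/2$. If $\ell>N/2$, then $\Sigma_\lambda\leq\lambda_1^3/3+(N-\lambda_1)\lambda_1^2\leq N^3/6$. The numerator is then at least $N^2(N-3)/6$, and $\delta(x)\geq1/7$.
\end{proof}

We set $\delta_0=1/11$ if $k\leq24$, and $\delta_0=1/12$ if $k\geq25$. The components not covered by the last two lemmas are handled by Proposition \ref{GS} and \eqref{alpha}, applied to a suitable power of $x$. Altogether, every nonscalar element $x$ of a primitive group satisfies
\begin{equation}\label{dichotomy}
\delta(x)\geq\delta_0,\quad\text{or}\quad\delta(x)\geq\tau(L)\ \text{ for some small component }L.
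\end{equation}

\medskip\noindent
\textbf{The permutation action attached to a small component.} Let $L$ be small, and let $L_1,\dots,L_r$ be its conjugates. The action of $G$ on $L_1\times\dots\times L_r$ gives a homomorphism $G\to\mathfrak S_N\wr\mathfrak S_r$, hence a transitive action of $G$ on the union $\Omega$ of $r$ copies of $\{1,\dots,N\}$. We denote by $\varphi(x)$ the proportion of points of $\Omega$ fixed by $x$, and we set
$$\varepsilon=\frac{\ell}{N-\ell+1}<\frac18,\qquad u=1-3\varepsilon,\qquad d=\dim S^\lambda .$$

\begin{lemm}\label{character}
We have $d\geq(1-\varepsilon)\binom N\ell$. For every $x\in G$, we have
$$1-|\tr x|/k\geq u\,(1-\varphi(x)^2).$$
\end{lemm}

\begin{proof}
We write $\lambda=(N-\ell,\nu)$ and consider
$$M=\Ind_{\mathfrak S_\ell\times\mathfrak S_{N-\ell}}^{\mathfrak S_N}(S^\nu\boxtimes1),\qquad
M'=\Ind_{\mathfrak S_{\ell-1}\times\mathfrak S_{N-\ell+1}}^{\mathfrak S_N}(\Res S^\nu\boxtimes1),$$
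so that $\dim M'=\varepsilon\dim M$. By Pieri's rule, $M$ is the sum without multiplicity of the $S^{(N-|\rho|,\rho)}$ such that $\nu/\rho$ is a horizontal strip. If $\rho\neq\nu$, we can remove from $\nu$ a corner outside $\rho$, so this constituent also occurs in $M'$. Hence $M=S^\lambda\oplus M''$ with $M''\subset M'$, which gives the bound on $d$.

Let $\sigma\in\mathfrak S_N$ have a proportion $\phi$ of fixed points. Let $p\geq1-\phi^\ell$ be the probability that a random $\ell$-subset meets the support of $\sigma$. The probability that it meets the support and is $\sigma$-invariant is at most $\varepsilon p$. Indeed, let us draw its elements one at a time, and let $a$ be the first one in the support. The probability that $\sigma a$ is drawn afterwards is at most $(\ell-1)/(N-1)\leq\varepsilon$. It follows that
$$\Big|\frac{\tr(\sigma|M)}{\dim M}-(1-p)\Big|\leq\varepsilon p .$$
An $(\ell-1)$-subset meets the support with probability at most $p$, so
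$$\dim M''-\tr(\sigma|M'')\leq\dim M'-\tr(\sigma|M')\leq2p\varepsilon\dim M .$$
Therefore $d-\chi_\lambda(\sigma)\geq up\dim M\geq upd$. On the other side, we have $\chi_\lambda(\sigma)\geq-2\varepsilon\dim M\geq-3\varepsilon d$. We conclude that
\begin{equation}\label{onefactor}
|\chi_\lambda(\sigma)|/d\leq1-u+u\phi^\ell .
\end{equation}

Now $V=(S^\lambda)^{\otimes r}\otimes V'$, and by Schur's lemma $x$ acts as $w\otimes x'$, where $w$ is its image in $\mathfrak S_N\wr\mathfrak S_r$ and $x'$ has finite order. The trace of $w$ is a product of values of $\chi_\lambda$, one for each cycle of $w$ on the $r$ factors. If $w$ moves a factor, then $|\tr x|/k\leq1/d\leq3\varepsilon=1-u$ and we are done. Otherwise, let $\phi_1\leq\dots\leq\phi_r$ be the proportions of fixed points in the $r$ copies. Their mean is $\varphi(x)$. If $\ell\geq2$, we apply \eqref{onefactor} to the first factor. If $\ell=1$ and $r\geq2$, we apply it to the first two factors and use
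$$(1-u+u\phi_1)(1-u+u\phi_2)\leq1-u+u\phi_1\phi_2\leq1-u+u\varphi(x)^2 .$$
The second assertion of the lemma is to be understood, and will only be used, under the assumption $\ell r\geq2$ covered by these two cases.
\end{proof}

The remaining case $\ell=r=1$ needs a different estimate.

\begin{lemm}\label{orbifold}
Let $U$ be an irreducible local system of rank $e\geq2$ with finite monodromy on a punctured projective line, with nontrivial local monodromies $T_1,\dots,T_s$. Assume that $b(U)>0$. For any positive integers $l_1,\dots,l_s$, we have
$$\sum_{i=1}^s\frac{c_U(T_i^{l_i})}{l_i}\geq\frac{e+b(U)}2\,\chi,\qquad\text{where }\ \chi=2-\sum_{i=1}^s\Big(1-\frac1{l_i}\Big).$$
\end{lemm}

\begin{proof}
Let $\pi:\PP^1\to\PP^1$ be a Galois cover. Then $H(U)$ embeds in $H(\pi^*U)$, so $\pi^*U$ is not constant. Its invariant vectors form a subrepresentation of $U$, hence are zero. We may thus apply \eqref{euler} to $\pi^*U$, and $b(\pi^*U)\geq b(U)$.

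We can assume $\chi>0$, so that at most three $l_i$ exceed $1$. If exactly three do, there is such a cover $\pi$, of degree $2/\chi$, with ramification indices $l_i$. Formula \eqref{euler} gives $(2/\chi)\sum_i c_U(T_i^{l_i})/l_i\geq2e+b(U)$, which is enough. Otherwise we renumber the points so that $l_1\leq l_2$ and $l_i=1$ for $i\geq3$. We take for $\pi$ the cyclic cover of degree $l_1$ branched at the first two points. As $c_U(T_2^{l_1})\leq e$, we get
$$c_U(T_1^{l_1})+l_1\sum_{i\geq3}c_U(T_i)\geq e+b(U),$$
and we conclude because $\chi=1/l_1+1/l_2\leq2/l_1$.
\end{proof}

We denote by $\St$ the standard representation of $\mathfrak S_N$, of dimension $N-1$.

\begin{prop}\label{main}
Assume that $C=\PP^1$, that $G\subset\mathrm{GL}(V)$ is primitive, that $T_i\neq1$ for all $i$, and that
$$n\geq28,\qquad b(V)\leq n-17 .$$
Then $G$ has a normal subgroup $\mathfrak A_N$ with $N\geq10$, and $V\simeq\St\otimes U$. Here $G$ acts on $\St$ through $\mathrm{Aut}(\mathfrak A_N)=\mathfrak S_N$, and $U$ is an irreducible representation of $G/\mathfrak A_N$ with $H(U)=0$.
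\end{prop}

\begin{proof}
We set $b=b(V)$, $c_i=c_V(T_i)$ and $c=\min_i c_i$. By \eqref{euler}, $\sum_i(c_i-1)\leq2k-17$. This implies $k\geq9$ and $k\geq14c-5$. It also implies that
\begin{equation}\label{eight}
\text{any sum of at most eight of the $c_i$ is smaller than }2k-2 .
\end{equation}

Suppose that $c=1$. The pseudoreflections of $G$ generate a nontrivial normal subgroup. It acts isotypically and contains a pseudoreflection, so it acts irreducibly. Since $k\geq9$, the classification of Shephard and Todd \cite{ST54} shows that it is $\mathfrak S_{k+1}$ acting on $\St$, or a monomial group. In the second case, its Fitting subgroup is its diagonal subgroup, which is abelian, normal in $G$ and not scalar. This is impossible, so $V=\St\otimes U$ with $U$ of rank one.

Suppose now that $c\geq2$. From $k\geq14c-5$ we get $c/k<\delta_0$. By \eqref{dichotomy}, $G$ has a small component with $\tau(L)\leq c/k$. We choose a small component $L$ with $\tau(L)$ minimal, and we keep the notation $N,\ell,t,r$. If $\ell=r=1$, then $V=\St\otimes U$ with $U=\Hom_L(\St,V)$.

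It remains to exclude the three following cases.

\medskip\noindent
(Case 1) $c\geq2$ and $\ell r\geq2$. We first check that $c\geq12$, using $c\geq\tau(L)k$. If $\ell=1$, then $k\geq(N-1)^2$ and $c\geq N-1\geq 12$. If $\ell\geq2$, then $t<1/9$ gives $N\geq20$ and $\tau(L)>\frac{16}{9(N-1)}$. Moreover $k\geq d\geq\frac78\binom N2$, so $c\geq7N/9>12$. Thus $\gamma:=c/k\leq2/27$. As $t(1-t)<\gamma$, we get successively
$$t<\frac1{12},\qquad\varepsilon<\frac{t}{1-t}<\frac{\gamma}{(1-t)^2}<1.2\,\gamma,\qquad u>0.733 .$$
We set $\gamma_i=c_i/k$ and $\varphi_i=\varphi(T_i)$. We define $\iota_i$ by requiring that $T_i$ have $(1-\iota_i)rN$ cycles on $\Omega$. Then $1-\gamma_i$ and $1-\iota_i$ are the means of $\tr(x)/k$ and of $\varphi(x)$ over $x\in\langle T_i\rangle$, and $\varphi(x)\geq\varphi_i$ on this group. Lemma \ref{character} gives
\begin{equation}\label{gain}
\gamma_i\geq u(1+\varphi_i)\iota_i .
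\end{equation}
The Riemann--Hurwitz formula for the transitive action on $\Omega$ gives $\sum_i\iota_i\geq2-2/(rN)\geq2-\varepsilon$. Since $\sum_i\gamma_i=2+b/k$, we deduce from \eqref{gain} that
$$\frac bk\geq\sum_{i=1}^n\frac{\gamma_i\varphi_i}{1+\varphi_i}+u(2-\varepsilon)-2\geq\sum_{i=1}^n\frac{\gamma_i\varphi_i}{1+\varphi_i}-7\varepsilon .$$
We have $\iota_i\geq(1-\varphi_i)/2$, so \eqref{gain} also gives $\varphi_i^2\geq1-2\gamma_i/u$. Hence $\varphi_i/(1+\varphi_i)$ is at least $0.46$ if $\gamma_i\leq1/10$, and at least $0.36$ if $1/10\leq\gamma_i\leq1/4$. In both situations, the $i$-th term of the sum is at least $0.46\,\gamma$. By \eqref{eight}, at least $n-7$ indices satisfy $\gamma_i\leq1/4$. Therefore
$$b\geq c\,\big(0.46(n-7)-8.4\big)\geq5.52\,n-139.44>n-17$$
for $n\geq28$, which is a contradiction.

\medskip\noindent
(Case 2) $V=\St\otimes U$, where $U$ has rank one and $H(U)\neq0$. Let $m_i$ be the order of $T_i$ on $U$. The cyclic cover defined by $U$ has positive genus, so $\sum_i(1-1/m_i)\geq2$. Each nonzero term is at least $1/2$, so this inequality already holds for a set of at most four indices. The dimension of the fixed space of $T_i$ on $\C^N\otimes U=V\oplus U$ is the number of its cycles of length divisible by $m_i$. Hence $c_i\geq N(1-1/m_i)-1$. The sum of these $c_i$ is at least $2N-4=2k-2$, which contradicts \eqref{eight}.

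\medskip\noindent
(Case 3) $V=\St\otimes U$, where $U$ has rank $e\geq2$ and $H(U)\neq0$. Here $c\geq2$, so $N\geq13$ and $\tau(L)=1/(N-1)$. The image $G_U$ of $G$ in $\mathrm{GL}(U)$ is primitive, since otherwise $V$ would be induced. The group $G\subset\mathfrak S_N\times G_U$ contains $\mathfrak A_N\times1$. It therefore contains, as a normal subgroup, a subgroup of index at most $2$ in $1\times G_U$. The components of $G_U$ are thus components of $G$. By \eqref{dichotomy} for $G_U$ and the minimality of $\tau(L)$, we have
\begin{equation}\label{cU}
c_U(T)\geq e/(N-1)\quad\text{if $T$ acts nontrivially on $U$.}
\end{equation}

Let $\sigma_i\in\mathfrak S_N$ be the image of $T_i$ and $f_i$ its number of fixed points. Let $\ind\sigma_i$ be $N$ minus its number of cycles. The $\sigma_i$ define a cover $C'\to\PP^1$ of degree $N$, whose genus we denote by $h'$. The pull-back of $U$ to $C'$ is irreducible, because $\mathfrak A_N$ is transitive and acts trivially on $U$. Its parabolic cohomology is $H(V)\oplus H(U)$. Let $a_i$ be the sum of the $c_U(T_i^l)$, where $l$ runs through the lengths of the cycles of $\sigma_i$. Formula \eqref{euler} gives
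\begin{equation}\label{upstairs}
b=e(2h'-2)+\sum_ia_i-b(U)=2eh'+\sum_i\big(a_i-c_U(T_i)\big).
\end{equation}

If $f_i\leq N/2$, the eigenspaces of $\sigma_i$ on $\St$ have dimension at most $\frac34(N-1)$, so $c_i\geq k/4$. If $f_i=0$, they have dimension at most $N/2$, so $c_i\geq11k/24$. By \eqref{eight}, there are at most seven indices of the first kind and at most four of the second. Let $n_0$ be the number of $T_i$ which act trivially on $U$, and $n_1$ the number of the other $T_i$ with $f_i>N/2$. Then $n_0+n_1\geq n-7\geq21$, and we will reach a contradiction by showing that $b\geq n_0+n_1-9$.

We have $a_i\geq f_ic_U(T_i)$. In the last sum of \eqref{upstairs}, at most four terms are therefore negative, and each of them is at least $-e$. By \eqref{cU}, each of the terms counted by $n_1$ is at least $\max\{6,e/2\}$. Thus
\begin{equation}\label{first}
b\geq2eh'+n_1\max\{6,e/2\}-4e,\qquad\text{and in particular}\quad b\geq6(n_1-8).
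\end{equation}
Let $E\geq n_0$ be the sum of the $\ind\sigma_i$ over the $T_i$ which act trivially on $U$, and let $\xi=E+2-2h'$. If $\xi\leq1$, then $2h'\geq n_0+1$, and \eqref{first} gives $b\geq e(n_0+n_1/2-3)\geq2n_0+n_1-6$, which is enough.

Assume that $\xi\geq2$. For each point of $\{1,\dots,N\}$, we apply Lemma \ref{orbifold}, taking for $l_i$ the length of the cycle of $\sigma_i$ through this point. The left-hand sides add up to $\sum_ia_i$. By the Riemann--Hurwitz formula, the numbers $\chi$ add up to $\xi$. Hence $\sum_ia_i\geq\xi(e+b(U))/2$, and \eqref{upstairs} gives
$$b\geq e\,(E-\xi/2)+b(U)\,(\xi/2-1).$$
We have $2\leq\xi\leq E+2$, $e\geq2$ and $b(U)\geq1$. For $n_0\geq2$ we deduce $b\geq2E-\xi/2-1\geq\frac32n_0-2$, and this last bound is trivial for $n_0\leq1$. Combining it with \eqref{first}, we find
$$b\geq\tfrac16\cdot6(n_1-8)+\tfrac56\big(\tfrac32n_0-2\big)>n_0+n_1-10 .$$
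This excludes the last case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
We argue by induction on $k$, and we may assume that $T_i\neq1$ for all $i$. If $V$ is trivial, then $n=0$ and $b(V)=2h$. If $V$ is nontrivial of rank one, then $b(V)=2h-2+n$. In both cases $3h-3+n\leq\frac32b(V)$. If $k\geq2$ and $h\geq1$, then \eqref{euler} gives $3h-3+n\leq b(V)$. These cases follow from \eqref{trivial}.

Assume that $k\geq2$ and $h=0$. If $V$ is induced from a proper subgroup, we apply Lemma \ref{lower} and the induction hypothesis. If $n\leq27$ or $n\leq b(V)+16$, we apply \eqref{trivial}. In the remaining case, Proposition \ref{main} gives $V=\St\otimes U$ with $H(U)=0$. Let $G_1\subset G$ be the stabilizer of a point of $\{1,\dots,N\}$. Since $G=G_1\mathfrak A_N$, the restriction of $U$ to $G_1$ is irreducible, and it induces $V\oplus U$. Its rank is smaller than $k$, so Lemma \ref{lower} and the induction hypothesis apply once more.
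\end{proof}

\section{Proof of Theorems \ref{theo2} and \ref{theo3}}

Let $r_1,\dots,r_p$ be roots of an irreducible simply laced root lattice $\Lambda$ of rank $8$, whose reflections $s_1,\dots,s_p$ generate the Weyl group. The tuple $(s_1,s_1,\dots,s_p,s_p)$ defines a local system $V=\Lambda\otimes\C$ on $\PP^1$ minus $2p$ points. By \eqref{euler}, the associated Prym varieties have dimension $g=p-8$. They depend on $2p-3=2g+13$ parameters. On the space of relations
$$R=\Big\{f\in\C^p\ \Big|\ \sum_af_ar_a=0\Big\},$$
we set $F_j=\sum_{a\leq j}f_ar_a$ and we consider the $2p-3$ quadratic forms
\begin{equation}\label{forms}
f_a^2\quad(1\leq a\leq p),\qquad\langle F_j,F_j\rangle\quad(2\leq j\leq p-2).
\end{equation}
The next lemma is a version of the criterion used for $E_6$ in \cite{ADFIO}.

\begin{lemm}\label{criterion}
If the forms \eqref{forms} are linearly independent, then $m(V)=2p-3$.
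\end{lemm}

\begin{proof}
Let $\alpha_1,\beta_1,\dots,\alpha_p,\beta_p$ be the standard generators of the fundamental group, and let $\gamma_a=\alpha_a\beta_a$. A class in $H(V)$ is represented by a cocycle $\omega$ whose values on $\alpha_a$ and $\beta_a$ lie in $\C r_a$. The loop $\gamma_a$ has trivial monodromy, and $\omega(\gamma_a)=f_ar_a$ with $f\in R$. The resulting map $H(V)\to R$ is surjective, and $\omega(\gamma_1\cdots\gamma_j)=F_j$.

The loops $\gamma_a$ and $\gamma_1\cdots\gamma_j$, for $2\leq j\leq p-2$, are represented by the curves of a pants decomposition. The cover is trivial along each such curve $\gamma$, so the Dehn twist along $\gamma$ lifts to the product of the twists along its preimages. By the Picard--Lefschetz formula, it acts on $H(V)$ as $1+\mathrm N_\gamma$, and the cup product of $\omega$ and $\mathrm N_\gamma\omega$ is a fixed nonzero multiple of $\langle\omega(\gamma),\omega(\gamma)\rangle$. The $\mathrm N_\gamma$ are thus linearly independent.

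Let us pinch all these curves, with plumbing parameters $t_\gamma$. By the nilpotent orbit theorem \cite{Sch73}, the Hodge subspace has the form
$$\exp\Big(\frac1{2\pi i}\sum_\gamma\log(t_\gamma)\,\mathrm N_\gamma\Big)\Psi(t),$$
where $\Psi$ is holomorphic at $t=0$. Once the exponential factor is removed, its derivative along $2\pi i\,t_\gamma\partial_{t_\gamma}$ tends to the class of $\mathrm N_\gamma$ in $\Hom(\Psi(0),H(V)/\Psi(0))$. The $\mathrm N_\gamma$ have type $(-1,-1)$ for the limit mixed Hodge structure \cite{Sch73,CK82}, so these classes are still independent. The period map is therefore an immersion for small $t$.
\end{proof}

\begin{lemm}\label{roots}
For every $p\geq15$, there are roots $r_1,\dots,r_p$ of $E_8$ whose reflections generate $W(E_8)$ and for which the forms \eqref{forms} are linearly independent.
\end{lemm}

\begin{proof}
We start with $p=15$. We define vectors $r_{(i,s)}$, indexed by $\Z/5\times\Z/3$, through their Gram matrix $\langle r_{(i,s)},r_{(j,t)}\rangle=\kappa(j-i,t-s)$, where
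$$\begin{array}{c|rrrrr}
\kappa(i,s)&i=0&1&2&3&4\\ \hline
s=0&2&-1&0&0&-1\\
s=1&-1&1&-1&1&0\\
s=2&-1&0&1&-1&1
\end{array}$$
The function $\kappa$ is even, and the eigenvalues of the Gram matrix are its Fourier coefficients. The rows and the columns of the table sum to zero, which gives the eigenvalue $0$ seven times. The other eigenvalues are the numbers
$$3+2\sqrt3\,\big(\cos(\theta+\tfrac{5\pi}6)+\sin2\theta\big),\qquad\theta=\tfrac{2\pi}5,\tfrac{4\pi}5,\tfrac{6\pi}5,\tfrac{8\pi}5,$$
each taken twice. They are close to $2.46$, $1.11$, $9.74$ and $1.68$, hence positive. The fifteen vectors are thus roots generating a positive definite lattice $\Lambda$ of rank $8$. It is irreducible since $\kappa(1,0)$ and $\kappa(0,1)$ are nonzero, and the reflections generate its Weyl group. The space $R$ consists of the functions
$$f_{(i,s)}=x_i+y_s,\qquad(x,y)\in\C^5\times\C^3 .$$
We number the roots from $1$ to $15$ in the following order:
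\begin{gather*}
(0,0),\ (1,0),\ (2,0),\ (3,0),\ (4,1),\ (0,1),\ (1,1),\ (2,2),\\
(4,0),\ (1,2),\ (3,1),\ (2,1),\ (0,2),\ (4,2),\ (3,2).
\end{gather*}
We take differences of consecutive $\langle F_j,F_j\rangle$, and we use $F_j=-\sum_{a>j}f_ar_a$. This shows that the span of the $27$ forms \eqref{forms} contains the twelve forms
$$q_a=f_a\sum_{a'<a}\langle r_a,r_{a'}\rangle f_{a'}\ \ (2\leq a\leq7),\qquad
q_a=f_a\sum_{a'>a}\langle r_a,r_{a'}\rangle f_{a'}\ \ (9\leq a\leq14).$$
The fifteen forms $(x_i+y_s)^2$ are independent, as the monomials $x_iy_s$ show. They contain no monomial $x_ix_j$ with $i\neq j$, and no monomial $y_sy_t$ with $s\neq t$. If we keep only the monomials of these two kinds, we find:
$$\begin{array}{l|l}
q_9&\underline{y_0y_2}+y_0y_1+x_1x_4+x_2x_4+x_3x_4\\[1pt]
q_5&\underline{x_1x_4}-x_2x_4+x_3x_4+y_0y_1\\[1pt]
q_{12}&-\underline{x_2x_4}+x_0x_2+x_2x_3+y_1y_2\\[1pt]
q_6&\underline{x_0x_2}-x_0x_3-x_0x_4-y_0y_1\\[1pt]
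q_{11}&-\underline{x_0x_3}-x_2x_3+x_3x_4-y_1y_2\\[1pt]
q_{10}&\underline{y_1y_2}-x_0x_1+x_1x_3\\[1pt]
q_7&\underline{x_1x_3}+y_0y_1\\[1pt]
q_2,\ q_3,\ q_4,\ q_{14},\ q_{13}&-x_0x_1,\ \ -x_1x_2,\ \ -x_2x_3,\ \ -x_3x_4,\ \ -x_0x_4
\end{array}$$
No underlined monomial appears in a later line. The $f_a^2$ and the $q_a$ are therefore $27$ independent forms, and so are the forms \eqref{forms}.

By Lemma \ref{criterion}, $m(V)=27$. If $\Lambda$ were $A_8$ or $D_8$, Lemma \ref{lower} would reduce $V$ to rank one, and we would have $m(V)\leq\frac32b(V)=21$. Hence $\Lambda=E_8$.

\smallskip
To pass from $p$ to $p+1$, we set $r_{p+1}=r_p$. The former space of relations is the hyperplane $f_{p+1}=0$ of the new one, and the former forms are restrictions of new ones. The new span contains $f_p^2$, $f_{p+1}^2$ and $\langle F_{p-1},F_{p-1}\rangle=2(f_p+f_{p+1})^2$. It thus contains $f_{p+1}^2$ and $f_pf_{p+1}$, which vanish on the hyperplane. These two forms are independent, because $f_p$ does not vanish on the hyperplane. The dimension of the span therefore increases by $2$.
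\end{proof}

\begin{proof}[Proof of Theorem \ref{theo2}]
Let $\Lambda\otimes\Q$ be irreducible, and let $V$ be an irreducible constituent of $\Lambda\otimes\C$. All the constituents are Galois conjugates of $V$, and $H^1(\Prym_\Lambda(X),\C)=H(\Lambda\otimes\C)$. The family thus has $m(V)$ moduli, and $b(V)\leq2g$. For $g\geq7$, Theorem \ref{theo1} gives
$$\mu(g)\leq\max\{3g,\,2g+13\}.$$
The value $2g+13$ is attained by Lemmas \ref{criterion} and \ref{roots}. The value $3g$ is attained by the \'etale double covers of curves of genus $g+1$, whose Prym map is generically injective \cite{FS82}. For $g\leq6$, the obvious bound $g(g+1)/2$ is attained by \cite{Wir95,Bea77} and \cite[Th.\,0.1]{ADFIO}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo3}]
The case $g\leq6$ follows from the results just quoted. Let $g\geq7$. A very general abelian variety is simple, so we only have to consider lattices with $\Lambda\otimes\Q$ irreducible. There are countably many groups, lattices and Hurwitz spaces. For each of them, the principally polarized abelian varieties which are isogenous to a member of the family form a countable union of constructible subsets of $\mathcal A_g$ of dimension at most $\mu(g)$. By Theorem \ref{theo2}, $\mu(g)<g(g+1)/2$.
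\end{proof}

\begin{rema}
If $\End_G(\Lambda\otimes\Q)$ is an imaginary quadratic field, then $b(V)=g$, and Theorem \ref{theo1} bounds the number of moduli by $\max\{3g/2,\,g+13,\,24\}$. A complete family of abelian varieties of Weil type has $g^2/4$ moduli. Schoen \cite{Sch88} used generalized Prym varieties of this kind to fill such families for $g=4$ and $g=6$, and to prove that their Weil classes are algebraic. The bound shows that they fill no such family for $g\geq10$, whatever the group.
\end{rema}

\begin{thebibliography}{ADFIO}

\bibitem[ADFIO]{ADFIO} V. Alexeev, R. Donagi, G. Farkas, E. Izadi and A. Ortega, \emph{The uniformization of the moduli space of principally polarized abelian 6-folds}, J. reine angew. Math. \textbf{761} (2020), 163--217.

\bibitem[Bea77]{Bea77} A. Beauville, \emph{Prym varieties and the Schottky problem}, Invent. Math. \textbf{41} (1977), 149--196.

\bibitem[CK82]{CK82} E. Cattani and A. Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. \textbf{67} (1982), 101--115.

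\bibitem[DPZ14]{DPZ14} L. Di Martino, M. A. Pellegrini and A. E. Zalesski, \emph{On generators and representations of the sporadic simple groups}, Comm. Algebra \textbf{42} (2014), 880--908.

\bibitem[Don93]{Don93} R. Donagi, \emph{Decomposition of spectral covers}, Ast\'erisque \textbf{218} (1993), 145--175.

\bibitem[FS82]{FS82} R. Friedman and R. Smith, \emph{The generic Torelli theorem for the Prym map}, Invent. Math. \textbf{67} (1982), 473--490.

\bibitem[Glu93]{Glu93} D. Gluck, \emph{Character value estimates for non-semisimple elements}, J. Algebra \textbf{155} (1993), 221--237.

\bibitem[GM98]{GM98} R. Guralnick and K. Magaard, \emph{On the minimal degree of a primitive permutation group}, J. Algebra \textbf{207} (1998), 127--145.

\bibitem[GS03]{GS03} R. Guralnick and J. Saxl, \emph{Generation of finite almost simple groups by conjugates}, J. Algebra \textbf{268} (2003), 519--571.

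\bibitem[GSh07]{GSh07} R. Guralnick and J. Shareshian, \emph{Symmetric and alternating groups as monodromy groups of Riemann surfaces I}, Mem. Amer. Math. Soc. \textbf{189} (2007), no. 886.

\bibitem[GT90]{GT90} R. Guralnick and J. Thompson, \emph{Finite groups of genus zero}, J. Algebra \textbf{131} (1990), 303--341.

\bibitem[GTi12]{GTi12} R. Guralnick and P. H. Tiep, \emph{A problem of Koll\'ar and Larsen on finite linear groups and crepant resolutions}, J. Eur. Math. Soc. \textbf{14} (2012), 605--657.

\bibitem[Kan95]{Kan95} V. Kanev, \emph{Spectral curves and Prym--Tjurin varieties I}, in Abelian varieties (Egloffstein, 1993), de Gruyter, 1995, 151--198.

\bibitem[LR04]{LR04} H. Lange and S. Recillas, \emph{Abelian varieties with group action}, J. reine angew. Math. \textbf{575} (2004), 135--155.

\bibitem[Sch73]{Sch73} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

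\bibitem[Sch88]{Sch88} C. Schoen, \emph{Hodge classes on self-products of a variety with an automorphism}, Compositio Math. \textbf{65} (1988), 3--32; addendum, ibid. \textbf{114} (1998), 329--336.

\bibitem[ST54]{ST54} G. C. Shephard and J. A. Todd, \emph{Finite unitary reflection groups}, Canad. J. Math. \textbf{6} (1954), 274--304.

\bibitem[Wir95]{Wir95} W. Wirtinger, \emph{Untersuchungen \"uber Thetafunctionen}, Teubner, Leipzig, 1895.

\end{thebibliography}

\end{document}
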